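\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\ws}{\widetilde\Sigma}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bt}{\boldsymbol\theta}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
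\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Determinants of discrete Dirac operators and dimers on flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed flat surface with conical singularities of arbitrary angles, and a bipartite isoradial graph having these singularities among its face centers. We find the asymptotics of the determinants of the discrete Dirac operators as the radius tends to zero, constant factor included. The answer is the product of Kenyon's local factor, an explicit power of the radius, and zeta-regularized determinants of continuous Dirac operators. The asymptotics of the dimer partition function follow. The results hold in every genus, with no periodicity assumption and no bound on the rhombus angles.
\end{abstract}

\maketitle

\section{Introduction}

The {\bf dimer partition function} of an edge-weighted graph $\G$ is the weighted count of its perfect matchings. If $\G$ is bipartite and drawn on a closed oriented surface $\Si$ of genus $g$, it is a signed sum of the determinants of $2^{2g}$ {\bf Kasteleyn matrices}. The theory of free fermions on $\Si$ likewise involves $2^{2g}$ determinants, those of the Dirac operators of the spin structures \cite{AMV}.

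Cimasoni \cite{Cim} made this analogy precise for isoradial graphs on flat surfaces with cone angles in $2\pi\Z$. He defined discrete Dirac operators, and his main theorem states that they are Kasteleyn matrices exactly when two conditions hold: (i) the cone angles in the faces are odd multiples of $2\pi$, and (ii) the alternating sum of the angles along each cycle lies in $2\pi\Z$. The dimer partition function is then a signed sum of discrete Dirac determinants. The theorem does not say how these are related to the continuous determinants.

For periodic graphs on the torus, this relation is known from Ferdinand \cite{Fer} and Kenyon--Sun--Wilson \cite{KSW}. Dub\'edat \cite{Dub} studied ratios of twisted determinants for Temperleyan isoradial graphs on the torus. In genus two, Costa-Santos and McCoy \cite{CSM} found numerically that such ratios are given by theta constants. The closest theorem in higher genus is due to Basok \cite{Bas}. For a class of regular t-embeddings on generic surfaces with cone angles $4\pi$, he proves that the ratios converge, and that the height function converges to the compactified free field. Asymptotics of the determinants themselves on conical surfaces are known for Laplacians on periodic lattices, by Finski \cite{Fin} and Izyurov--Khristoforov \cite{IK}. In \cite{IK}, each singularity contributes a lattice-dependent constant, and isoradial graphs are suggested as a further direction.

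This paper computes the Dirac determinants themselves, for all bipartite isoradial graphs and without Conditions (i) and (ii).

In Section~\ref{sec:Dirac}, we attach a discrete operator $D_L$ and a continuous one $\Delta_L=\bar\partial_L^*\bar\partial_L$ to each point $L$ of the torus $\cJ$ of spin structures twisted by flat unitary line bundles. We also define a class $\xi=\xi(\G)\in H^1(\Si;S^1)$. Under Condition (i), the operators of the spin structures are those of \cite{Cim}, and Condition (ii) reads $\xi=1$.

In Section~\ref{sec:inv}, we deform $D_L$ using Fock's elliptic weights \cite{Foc,BCT}, and we invert the deformed operator explicitly on a cone. The deformation parameter acts as a mass. In Section~\ref{sec:mass}, we compute the determinant at large mass up to an exponentially small error.

Section~\ref{sec:limit} removes the mass and proves the main result. To state it, let $\theta_e\in(0,\pi)$ be the angle of the rhombus of an edge $e$ at the endpoints of $e$, and give $e$ the weight $\nu(e)=2\sin(\theta_e/2)$. Orient edges from white to black. For a perfect matching $M$, the chain $M-\sum_e\frac{\theta_e}{2\pi}e$ is a cycle. Its class lies in a coset $\mathcal H_\G$ of $H_1(\Si;\Z)$ in $H_1(\Si;\R)$ that does not depend on $M$. Let $Z_h$ be the total weight of the matchings of class $h$, and let $\|h\|$ be the $L^2$ norm of the harmonic form Poincar\'e dual to $h$.

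\begin{thmintro}
Let $\Si$ be a closed connected oriented flat surface with conical singularities of arbitrary angles $\{\Theta_o\}_{o\in S}$. For a bipartite graph $\G$ isoradially embedded in $\Si$ with radius $\delta$ and with $S\subset V(\G^*)$, set $\mathcal Z(\G)=\delta^{2\varkappa}\exp\sum_e\cF(\theta_e)$, where
\[
\varkappa=\frac1{24}\sum_{o\in S}\Big(\frac{\Theta_o}{2\pi}-\frac{2\pi}{\Theta_o}\Big),\qquad
\cF(\theta)=\frac{\theta}{2\pi}\log\Big(2\sin\frac\theta2\Big)+\frac1{2\pi}\sum_{n\ge1}\frac{\sin n\theta}{n^2}.
\]
As $\delta\to0$, uniformly in $\G$, in $L\in\cJ$ and in $h\in\mathcal H_\G$,
\begin{gather}
\frac{|\det D_L|}{\mathcal Z(\G)}=\sqrt{\det\Delta_L\,\det\Delta_{L\otimes\xi}}+o(1),\label{eq:A}\\
\frac{Z_h}{\mathcal Z(\G)}=Ne^{-\frac\pi2\|h\|^2}+o(1),\qquad
\frac{Z(\G,\nu)}{\mathcal Z(\G)}=N\sum_{h\in\mathcal H_\G}e^{-\frac\pi2\|h\|^2}+o(1).\label{eq:B}
\end{gather}
Here $\det\Delta_L$ is the zeta-regularized determinant, set to zero if $\Delta_L$ has a kernel, and $N$ is its mean over $\cJ$.
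\end{thmintro}

In particular, under the conditions of Cimasoni's theorem, $|\det D_L|/\mathcal Z(\G)\to\det\Delta_L$ for each spin structure $L$. The function $\cF$ is the one in Kenyon's formula for the free energy of periodic isoradial graphs \cite{Ken}. No constant depending on the shape of $\G$ near the singularities appears. We obtain no rate of convergence, and we do not treat boundaries or singularities at vertices of $\G$ (see Remark~\ref{rem:Cim}).

\section{Dirac operators on flat surfaces}\label{sec:Dirac}

This section recalls what we need about the continuous operators, and then defines the discrete ones. Throughout, $A$ is the area of $\Si$ and $\ws$ is its universal cover. A {\bf cutoff} is a real, smooth, compactly supported function that is constant near each singularity. Positive constants $c,C$ do not depend on $\G$ unless stated otherwise, and $\delta$ is assumed small.

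\subsection{The continuous operators}\label{sub:cont}

Fix a spin structure $L_0$, and let $\cJ\simeq\mathrm{Pic}^{g-1}(\Si)$ consist of the bundles $L=L_0\otimes\eta$ with $\eta\in H^1(\Si;S^1)$. Sections of $\eta$ are functions on $\ws$ with multiplicative monodromy $\eta$. In isometric charts, $F\sqrt{dz}\mapsto\partial_{\bar z}F\sqrt{d\bar z}$ defines an operator $\bar\partial_L$ from $L$ to $\bar L_0\otimes\eta$. Its domain consists of the $L^2$ sections whose image, computed off $S$, is in $L^2$, and which lie in $L^p_{loc}$ for all $p<4$.

To interpret the last condition, write a section as $f\sqrt{d\upsilon}$ in a holomorphic coordinate $\upsilon$ centered at a singularity. H\"older's inequality gives $\partial_{\bar\upsilon}f\in L^{4/3}$, so $f$ is the sum of a $W^{1,4/3}$ function and a polar part. The condition excludes the polar part. Integration by parts then shows that $\bar\partial_L^*=-\partial_z$ on the domain defined in the same way, both on $\Si$ and on $\ws$. The kernel of $\bar\partial_L$ is $H^0(L)$, and the index is zero. (Compare the Szeg\H{o} extension in \cite{KK}.) We set $\Delta_L=\bar\partial_L^*\bar\partial_L$ and use two classical facts.

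The first is the heat expansion on conical spaces \cite{Che,Cho}: as $T\to0$,
\begin{equation}\label{eq:heat}
\tr e^{-T\Delta_L}=\frac A{\pi T}+\varkappa'+O(T),
\end{equation}
where $\varkappa'$ depends only on the cone angles. The same expansion holds for $\bar\partial_L\bar\partial_L^*$, and for traces per fundamental domain on $\ws$. Indeed, finite propagation speed reduces all of these, up to $O(T^\infty)$, to infinite cones, where our domain is invariant under dilation and conjugation. The equality $\varkappa'=\varkappa$ will come out of the proof.

The second concerns the dependence on $L$. Represent each $y\in H^1(\Si;\R)$, linearly in $y$, by a closed form vanishing near $S$, and let $L_y=L_0\otimes e^{2\pi iy}$. When $\bar\partial_{L_y}$ is invertible, write the kernel of its inverse near the diagonal as $\frac1{\pi(z-z')}+U_y(z,z')$. The form $U_y(z,z)dz$ depends only on the complex structure and is holomorphic on $\Si$. Quillen's variation formula \cite{Qui} reads
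\begin{equation}\label{eq:Quillen}
d\log\det\Delta_{L_y}=2\Re\varpi_y,\qquad \varpi_y(a)=2\pi i\int_\Si a_{\bar z}\,U_y(z,z)\,d\mathrm{Area}.
\end{equation}
Its proof is local on the support of $a$, so it applies both to our metric and to a smoothing of it near $S$. The known formula for smooth metrics \cite{AMV} therefore carries over:
\begin{equation}\label{eq:theta}
\det\Delta_{L_y}=|\bt(y)|^2e^{-\pi|y|^2},\qquad\text{whence}\qquad\varpi_y=d\log\bt(y)-\pi\bar y\cdot dy.
\end{equation}
Here $H^1(\Si;\R)\simeq H^{0,1}(\Si)$ is identified with $\mathbb C^g$ so that $|y|$ is the Hodge norm, and $\bt$ is a constant multiple of the canonical theta function of the Jacobian. Thus $\bt$ is entire, and $\bt(y+n)=\epsilon_ne^{\pi y\cdot\bar n+\pi|n|^2/2}\bt(y)$ for $n\in H^1(\Si;\Z)$, with $|\epsilon_n|=1$.

\subsection{The discrete operators}

Let $\G$ be as in the theorem, with vertex set $B\sqcup W$. So $\Si$ is tiled by rhombi of side $\delta$, one for each edge. We identify faces with their centers. For an edge $e=(w,b)$, the letters $x$ and $y$ denote the faces on its right and on its left, $\gamma$ is its direction in a chart, and $\alpha=\gamma-\theta_e/2$, $\beta=\gamma+\theta_e/2$. For the sides of the rhombi we write $\alpha_{wx}=\arg(x-w)$ and $\alpha_{bx}=\arg(b-x)$, so that $\alpha_{wx}=\alpha_{by}=\alpha$ and $\alpha_{wy}=\alpha_{bx}=\beta$. Summing all the $\theta_e$ gives $|B|=|W|$.

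\begin{definition}
The {\bf discrete Dirac operator} $D_L\colon\bigoplus_bL_b\to\bigoplus_w(\bar L_0\otimes\eta)_w$ is given in the frames $\sqrt{dz}$ and $\sqrt{d\bar z}$ by $(D_Lf)(w)=\sum_{e=(w,b)}\nu(e)e^{i\gamma}f(b)$.
\end{definition}

The angles around each vertex add up to $2\pi$. Hence there is a function $\phi$ from the faces of $\ws$ to $\R/2\pi\Z$ with $\phi_y-\phi_x=\theta_e$, unique up to a constant. This is the {\bf discrete Abel map} of \cite{Foc}, and $\delta e^{i\phi}$ is the origami map of \cite{CLR}. We let $\xi$ be the monodromy of $e^{i\phi}$. In a chart, $\phi_w=\phi_x-\alpha_{wx}$ and $\phi_b=\phi_x+\alpha_{bx}$ do not depend on the adjacent face $x$, and
\begin{equation}\label{eq:phi}
\phi_x+\theta_e/2=\phi_w+\gamma=\phi_b-\gamma.
\end{equation}

\begin{proposition}\label{prop:flat}
The phases of $D_L$ are Kasteleyn flat: their alternating product around a face of degree $2k$ is $(-1)^{k+1}$. Moreover, $D_{L_0\otimes\eta}$ is gauge equivalent to a Kasteleyn matrix if and only if $\eta^2\xi=1$, an equation with $2^{2g}$ solutions.
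\end{proposition}
\begin{proof}
Center $z$ at the face, and use the unit frames along $\sqrt{dz/z}$ and its conjugate. The phases on the boundary become alternately $i$ and $-i$. These frames change sign after one turn, whatever the cone angle. This proves the first claim. By \eqref{eq:phi}, $e^{2i\gamma}=e^{i\phi_b}e^{-i\phi_w}$, so the squared phases form a cocycle of class $\eta^2\xi$. This proves the second.
\end{proof}

\begin{remark}\label{rem:Cim}
Under Condition (i), $\sqrt{dz}$ is single-valued near $S$. A spin structure $L$ then defines a discrete spin structure $\lambda$ in the sense of \cite{Cim}, and $\delta D_L$ is gauge equivalent to $D_\lambda$. The increment of $\phi$ along a cycle of $\G$ is the alternating sum in Condition (ii). Black singularities of angle $4\pi,6\pi,\dots$ are also allowed in the main theorem of \cite{Cim}, but summing the angles shows that they force $|W|>|B|$. So our setting contains every case of that theorem in which the Kasteleyn matrices are square.
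\end{remark}

\section{An elliptic deformation and its local inverse}\label{sec:inv}

In this section we work in a disc $U$ which is either flat or centered at a singularity $o$ of angle $\Theta$, at distance at least $4\delta$ from $\partial U$. In the flat case, $o$ denotes any face. In the singular case, we lift everything to the universal cover of $U\setminus\{o\}$, with the apex added. There $\arg$ is real-valued, the developing map serves as a chart, and $\rho$ denotes the deck rotation by $\Theta$.

\subsection{Fock's weights}

For $\ell>0$ and $q=e^{-\ell/2}$, set
\[
\vartheta(u)=\sum_{n\in\Z}q^{n^2}e^{inu},\qquad E(u)=2\sin\frac u2\prod_{n\ge1}\frac{(1-q^{2n}e^{iu})(1-q^{2n}e^{-iu})}{(1-q^{2n})^2},
\]
and $Q_\phi(u)=\vartheta(\phi+u)/(\vartheta(\phi)E(u))$. Under $u\mapsto u+i\ell$, the functions $\vartheta$ and $E$ are multiplied by $q^{-1}e^{-iu}$ and $-q^{-1}e^{-iu}$. So $Q_\phi$ has multipliers $-1$ and $-e^{-i\phi}$ along $2\pi$ and $i\ell$. It has residue $1$ at $0$. The operator $D_q$ is obtained from $D_L$ by replacing $\nu(e)$ with
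\[
\nu_q(e)=\nu_q(\phi_x,\theta_e),\qquad\nu_q(\phi,\theta)=\frac{E(\theta)}{\vartheta(\phi)\vartheta(\phi+\theta)}>0 .
\]
We write $D_q(e)=\nu_q(e)e^{i\gamma}$, and define the {\bf mass} $m=q/\delta$ and $m_*=m(1+1/\ell)$. The symbol $C_\ell$ stands for a bound of the form $Ce^{C/\ell}$, such as the product formulas for $\vartheta$ and $E$ provide. Since $C_\ell\le Ce^{C\delta m_*}$, any factor $e^{-cm_*}$ absorbs it.

Define meromorphic functions of $u$ by $\cE_o=1$ and
\begin{gather*}
\frac{\cE_y}{\cE_x}=e^{-i\theta_e/2}\frac{E(u-\alpha)}{E(u-\beta)},\\
f_b=e^{-i\alpha_{bx}/2}\frac{\vartheta(u-\phi_b)}{E(u-\alpha_{bx})}\,\cE_x,\qquad
g_w=e^{-i\alpha_{wx}/2}\frac{\vartheta(u+\phi_w)}{E(u-\alpha_{wx})}\,\cE_x^{-1}.
\end{gather*}
The ratios multiply to $1$ around each vertex, and $f_b,g_w$ do not depend on the adjacent face used. Both are $2\pi$-antiperiodic, and their multipliers along $i\ell$ are $-e^{i\phi_o}$ and $-e^{-i\phi_o}$. We have $f_{\rho b}(u+\Theta)=e^{-i\Theta/2}f_b(u)$, and the same for $g_w$. Also,
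\begin{equation}\label{eq:conj}
\overline{\cE_x(\bar u)}=e^{i(\phi_x-\phi_o)}\cE_x(u),\qquad\overline{(f_bg_w)(\bar u)}=e^{i(\phi_b-\phi_w)}(f_bg_w)(u).
\end{equation}
The following form of Fay's identity is the basis of \cite{Foc,BCT}.

\begin{lemma}\label{lem:Fay}
Let $H_x(u,u')=Q_{\phi_x}(u'-u)\,\cE_x(u)/\cE_x(u')$. Then $D_q(e)f_b(u)g_w(u')=H_y-H_x$. In particular, $\sum_{e\ni w}D_q(e)f_b=0$ and $\sum_{e\ni b}D_q(e)g_w=0$.
\end{lemma}
\begin{proof}
Divide by $\cE_x(u)/\cE_x(u')$. As functions of $u'$, both sides then have the multipliers of $Q_{\phi_x}$ and a single simple pole, at $\alpha$, with the same residue. Their difference is entire, bounded and antiperiodic, hence zero.
\end{proof}

We write $\int_\psi\cdot\,ds$ for the integral over $u=\psi+is$, $|s|\le\ell/2$. Letting $u'\to u$ in the lemma and integrating gives
\begin{equation}\label{eq:P}
P_e:=\frac{D_q(e)}{2\pi}\int_{\gamma+\pi}f_bg_w\,ds=\frac{\theta_e}{2\pi}+\frac\ell{2\pi}\Big(\frac{\vartheta'}{\vartheta}(\phi_y)-\frac{\vartheta'}{\vartheta}(\phi_x)\Big).
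\end{equation}
These numbers add up to $1$ around each vertex.

\subsection{Two estimates}

The next two lemmas need no bound on the angles. The first uses the monotone paths in Delaunay graphs of \cite{DFS}. Put $\omega(s)=e^{-|s|}+\delta m_*$.

\begin{lemma}\label{lem:decay}
Let $p\ne p'$ be joined by a segment whose interior avoids the singularity, and let $u=\psi+is$ with $\psi=\arg(p'-p)$ and $|s|\le\ell/2$.
\begin{enumerate}
\item If $p,p'$ lie in the closed faces $x,x'$, then $|\cE_x(u)/\cE_{x'}(u)|\le C_\ell\,e^{-c\omega(s)|p-p'|/\delta}$.
\item If $p,p'$ lie on edges incident to $b,w$ respectively, then $f_bg_w$ has no pole on $\Re u=\psi$. If moreover $(p,p')=(b,w)$ or $|s|\ge\ell/4$, then $|f_bg_w|\le C_\ell\,e^{-|s|}e^{-c\omega(s)|p-p'|/\delta}$.
\end{enumerate}
For $p'=o$ (resp.\ $p=o$), the second statement holds for $f_b$ (resp.\ $g_w$) alone, with $e^{-|s|/2}$ in place of $e^{-|s|}$.
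\end{lemma}
\begin{proof}
For real $a$, the product formula shows that $|E(a+is)|^2$ is a function of $s$ times $\prod_{k\in\Z}(1-\cos a/\cosh(s+k\ell))$. So the derivative of $\log|E(a+is)|$ with respect to $\cos a$ is at most $-\omega_0(s)$, where
\[
\omega_0(s)=\frac12\sum_{k\in\Z}\frac1{1+\cosh(s+k\ell)},\qquad c\,\omega(s)\le\omega_0(s)\le C(1+1/\ell).
\]
To prove (1), we may assume by continuity that the segment is generic. Follow it from $p'$ to $p$. Dual edges are orthogonal to primal ones, so each passage from a face $x_1$ to a face $x_2$ has $\Re(e^{-i\psi}(x_2-x_1))<0$. Since $y-x=\delta(e^{i\beta}-e^{i\alpha})$, we get
\[
\log|\cE_{x_2}/\cE_{x_1}|\le\omega_0(s)\Re(e^{-i\psi}(x_2-x_1))/\delta .
\]
Summing proves (1), as every point of a face is within $\delta$ of its center.

Since $\alpha\not\equiv\beta$, the order of $f_b$ at any point is at least the smaller of the orders of $\cE_x$ and $\cE_y$, for any edge at $b$. The same holds for $g_w$ with $\cE_x^{-1},\cE_y^{-1}$. So (1) excludes poles on the line. Next, $|\vartheta(u-\phi)/E(u-a)|\le C_\ell e^{-|s|/2}$ if $|s|\ge\ell/4$ or $\cos(\psi-a)\le0$. Every vertex $v$ has an adjacent face $x$ with $\cos(\psi-\alpha_{vx})\le0$, because all rhombus angles are less than $\pi$. This gives the remaining bounds.
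\end{proof}

\begin{lemma}\label{lem:exp}
Define $X_n$ on faces by $X_n(o)=0$ and $X_n(y)-X_n(x)=e^{in\beta}-e^{in\alpha}$. Then $X_1(x)=(x-o)/\delta$, the function $X_n$ is $n^2/\delta$-Lipschitz, and for $-\ell<\Im u<0$ and $\zeta=e^{-iu}$,
\[
\log\cE_x(u)=\sum_{n\ge1}\frac{\zeta^nX_n(x)+(q^2/\zeta)^n\overline{X_n(x)}}{n(1-q^{2n})}.
\]
\end{lemma}
\begin{proof}
The expansion follows from the product formula. Rescale a face of $\G^*$ so that it is inscribed in the unit circle. On its vertices, $X_n$ is $\pm z^n$ plus a constant. Triangulate it and interpolate affinely. If $a_0+a_1z+a_2\bar z$ agrees with $z^n$ at three points $z_j$ of the circle, then $a_1z^2+a_0z+a_2$ interpolates $z^{n+1}$. Hence $a_1$ and $a_2/z_1z_2z_3$ are the complete symmetric polynomials of degrees $n-1$ and $n-2$ in the $z_j$. So $|a_1|+|a_2|\le\binom{n+1}2+\binom n2=n^2$.
\end{proof}

\subsection{The inverse on a cone}

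In a flat disc, set
\begin{equation}\label{eq:G0}
G(b,w)=\frac1{2\pi}\int_{\arg(w-b)}f_bg_w\,ds .
\end{equation}
This is the local inverse of \cite{Ken,BCT}. On a cone we add a diffracted wave, on the model of Sommerfeld \cite{Som}. (A double integral for Fock's weights also appears in \cite{BT}, for the Aztec diamond.)

Let $Q^\Theta$ be the function with multipliers $-1$ and $-e^{-i\phi_o}$ along $\Theta$ and $i\ell$ whose only pole, modulo these periods, is a simple one of residue $1$ at $0$. Thus $Q^{2\pi}=Q_{\phi_o}$. Computing Fourier coefficients by residues gives
\begin{equation}\label{eq:Fourier}
Q^\Theta(z)=\frac{2\pi}\ell\sum_{k\in(\phi_o+\pi+2\pi\Z)/\ell}\frac{e^{-kz}}{1+e^{-k\Theta}}\qquad(0<\Re z<\Theta).
\end{equation}
Put $K(z)=Q^\Theta(z)+Q^\Theta(z-2\pi)$. For points $p,p'$ with $\varphi=\arg p-\arg p'$, define
\begin{multline*}
\Lambda_{p,p'}(F)=\sum_{n:\,|\varphi-n\Theta|<\pi}\frac{(-1)^n}{2\pi}\int_{\arg(\rho^np'-p)}F(u,u-n\Theta)\,ds\\
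-\frac1{4\pi^2}\int_{\arg p+\pi}\int_{\arg p'}F(u,u')K(u-u')\,ds'ds .
\end{multline*}
If $\varphi\in\pm\pi+\Theta\Z$, we take the limit from larger values of $\varphi$. We let $\Lambda^0_{p,p'}$ be the same expression without the term $n=0$, and set $G(b,w)=\Lambda_{b,w}(f_b\otimes g_w)$. Applying $\rho$ to $b$ or to $w$ multiplies $G$ by $-e^{-i\Theta/2}$. This is the monodromy of a spinor in the frame $\sqrt{dz}$, so $G$ descends to a kernel on $U$.

\begin{proposition}\label{prop:G}
In both cases $D_qG=1$ and $GD_q=1$ in $U$. If $d$ is the distance from $b$ to $w$ in $U$, then
\begin{equation}\label{eq:Gbound}
|G(b,w)|\le C_\ell\,\delta\,e^{-cm_*d}\Big(\frac1{\delta+d}+\frac1{\sqrt{|b-o|\,|w-o|}}\Big),
\end{equation}
the last term being absent for a flat disc.
\end{proposition}
\begin{proof}
We claim that $\Lambda_{p,p'}(f_b\otimes g_w)$ is constant as $p,p'$ move along edges incident to $b,w$, as long as $p\ne\rho^np'$ for all $n$. The integrands are $\ell$-periodic, and $g_w(u-n\Theta)$ is a constant multiple of $g_{\rho^nw}(u)$. By Lemma~\ref{lem:decay} and Cauchy's theorem, each term is locally constant while $\varphi\notin\pm\pi+\Theta\Z$. When $\varphi$ increases through $n\Theta-\pi$, the $n$th single integral appears. At the same moment the contours cross the pole $n\Theta$ of $Q^\Theta(z)$, of residue $(-1)^n$, and the last term jumps by the opposite amount. When $\varphi$ increases through $n\Theta+\pi$, the $n$th single integral disappears. The pole $n\Theta+2\pi$ of $Q^\Theta(z-2\pi)$ compensates for it, since $f_b$ is antiperiodic. This proves the claim. For $p,p'$ on one edge it also applies to $\Lambda^0$, with $p=p'$ allowed.

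To compute $\sum_{e=(w',b)}D_q(e)G(b,w)$, move $p$ from each $b$ to $w'$. If $w'\neq w$ in $U$, all terms now have the same contours, and the sum vanishes by Lemma~\ref{lem:Fay}. If $w'=w$, this applies to $\Lambda^0$, and the terms $n=0$ give $\sum_{e\ni w}P_e=1$. The identity $GD_q=1$ and the flat case are proved in the same way.

Lemma~\ref{lem:decay} bounds the single integrals by the first term of \eqref{eq:Gbound}. By \eqref{eq:Fourier}, convolution with $K$ between two vertical lines has norm at most $4\pi$ on $L^2(ds)$. So the double integral is at most $C\|f_b\|_2\|g_w\|_2$, which gives the second term.
\end{proof}

For $q=0$, we define $G$ as a limit point as $q\to0$. The proposition remains true, and \eqref{eq:G0} holds with $\ell=\infty$.

\section{The determinant at large mass}\label{sec:mass}

Unless $\xi=1$, the operator $D_q$ is defined only on $\ws$. We therefore work there, replace $\phi$ by $\phi+t$, and write $\langle\cdot\rangle$ for the mean over $t\in\R/2\pi\Z$. A dot denotes $\partial_\ell$.

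\subsection{The contribution of a singularity}

The following identity is the source of $\varkappa$. It is an analog, for arbitrary isoradial graphs, of the computations for massive theories on cones in \cite{CC}.

\begin{proposition}\label{prop:cone}
For an edge $e$ in a singular disc $U$, let $G^0(e)=\Lambda^0_{b,w}(f_b\otimes g_w)$, so that $D_q(e)G(b,w)=P_e+D_q(e)G^0(e)$. Let $\chi$ be a cutoff in $U$ equal to $1$ near $o$. For $m\ge1$,
\[
\Big\langle\sum_e\chi(w)\dot D_q(e)G^0(e)\Big\rangle=\frac1{24}\Big(\frac{2\pi}\Theta-\frac\Theta{2\pi}\Big)+O(e^{-cm_*}).
\]
\end{proposition}
\begin{proof}
Let $\varsigma(s)$ be the odd function with $\varsigma'=\frac2\ell\mathbf 1_{|s|\ge\ell/4}$, so that $\varsigma(\pm\ell/2)=\pm1/2$. Put $\nabla f_b=\dot f_b+i\varsigma(s)f_b'$. Differentiating $f_b(u+i\ell)=-e^{i\phi_o}f_b(u)$ in $\ell$ shows that $\nabla f_b$ has the same multiplier as $f_b$ between $s=-\ell/2$ and $s=\ell/2$. Near the real axis it is meromorphic, of order at least that of $f_b$ at every point. For $p,p'\in e$, we may thus define
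\[
Y_e(p,p')=D_q(e)\Lambda^0_{p,p'}(\nabla f_b\otimes g_w).
\]
The jumps cancel as before, the residues being taken in $u'$. Moving the $u'$-contour of the double integral has no other effect. On the other hand, $(\partial_\psi+i\partial_s)\nabla f_b=-\varsigma'f_b'$ for $u=\psi+is$. So the derivative of any term with respect to the position of its $u$-contour is the same term with $-\varsigma'f'_b$ in place of $\nabla f_b$.

Now $Y_e(p,p)$ depends only on $\psi=\arg p$; call it $Y_e(\psi)$. By Lemma~\ref{lem:Fay},
\[
Y_e'(\psi)=j_x(\psi)-j_y(\psi),\qquad\text{where }j_x(\arg p)=\Lambda^0_{p,p}(\varsigma'\partial_uH_x)\text{ for }p\in x .
\]
These quantities are invariant under $\rho$. The same lemma and its derivatives give
\[
\sum_{e\ni b}Y_e(\arg b)=0,\qquad\sum_{e\ni w}Y_e(\arg w)=-\sum_{e\ni w}\dot D_q(e)G^0(e).
\]
By Stokes' formula in each face, the sum to be averaged therefore equals
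\begin{equation}\label{eq:Stokes}
\sum_e\int_ed(\chi Y_e)=-\Theta j_o+\sum_e\int_eY_e\,d\chi-\sum_x\int_xj_x\,d\chi\wedge d\psi .
\end{equation}
Here $j_o$ is constant, because $H_o=-Q^{2\pi}(2\pi-z)$ depends only on $z=u-u'$.

For the same reason, $\varsigma'$ can be replaced by its mean $1/\ell$ in $j_o$. The function $H_o$ is holomorphic for $0<\Re z<2\pi$. Move the integral against $Q^\Theta(z)$ close to the left side of this strip, and the one against $Q^\Theta(z-2\pi)$ close to the right side. The residues cancel the single integrals, and \eqref{eq:Fourier} yields
\[
j_o=\frac1\ell\sum_k\frac k{1+e^{2\pi k}}\cdot\frac{1-e^{k(2\pi-\Theta)}}{1+e^{-k\Theta}}=\frac1\ell\sum_kk\Big(\frac1{1+e^{2\pi k}}-\frac1{1+e^{\Theta k}}\Big).
\]
Averaging over $t$ replaces $\frac1\ell\sum_k$ by $\frac1{2\pi}\int_\R dk$. The summand is even and $\int_0^\infty\frac{k\,dk}{1+e^{\Theta k}}=\frac{\pi^2}{12\Theta^2}$, so $\langle-\Theta j_o\rangle$ is the announced constant.

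The other terms of \eqref{eq:Stokes} live on the support of $d\chi$. There $|p-o|$ is bounded below, and so are the distances $|p-\rho^np'|$ with $n\ne0$. By Lemma~\ref{lem:exp} and \eqref{eq:conj}, $|\partial_\ell\log\cE_x|\le C_\ell e^{-|s|}/\delta$, and the same bound holds for $\partial_u\log\cE_x$ when $|s|\ge\ell/4$. Such a factor is absorbed by $e^{-c\omega(s)/\delta}$. Hence $\nabla f_b$ and $\varsigma'f_b'$ may replace $f_b$ in the bounds of Lemma~\ref{lem:decay}.

As in \eqref{eq:Gbound}, this gives $|Y_e(b,w)|\le C\nu(e)\delta e^{-cm_*}$. Now move $p$ from $b$ to any point of $e$, and then $p'$ from $w$ to that point. The derivatives met along the way involve only $|s|\ge\ell/4$ and, in the double integral, $g_w$ on the line $\Re u'=\arg w$. They obey the same bound, hence so does $Y_e(\psi)$. Since $\sum_e\nu(e)\,\delta\,\mathrm{length}(e)\le2A$, the middle term of \eqref{eq:Stokes} is $O(e^{-cm_*})$.

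Finally, on $\Re z=\pi$ the Fourier coefficients of $Q_{\phi_x}(-z)$ and of its derivative have absolute sum at most $C_\ell$. The $L^2$ bound for $K$ and Lemma~\ref{lem:decay}(1) then give $|j_x|\le C_\ell\int_{-\ell/2}^{\ell/2}e^{-c\omega(s)/\delta}ds=O(e^{-cm_*})$.
\end{proof}

\subsection{Normalized operators}

Let $A_v=\delta^2\sum_{e\ni v}\sin\theta_e$ be the area of the {\bf star} of $v$, the union of the rhombi at $v$. We use the $\ell^2$ norm with weights $A_v$, and take kernels with respect to these weights. An {\bf edge operator of size $C$} is an operator
\[
(\mathcal Bf)(v)=A_v^{-1}\sum_{e=vv'}\mathcal B(v,e)f(v'),\qquad|\mathcal B(v,e)|\le C\delta^2\sin\theta_e .
\]
By Schur's test, its norm is at most $C$.

For $w\in W$, let $\phi^*_w$ be the value of $\phi$ on the right of an edge at $w$ of largest angle, and put $\varrho_w=2/\nu_q(\phi_w^*,\pi)$. Define
\[
\mathbb D_m=\frac{\delta\varrho_w}{2A_w}D_q,\qquad\cD_m=\begin{pmatrix}0&\mathbb D_m^*\\ \mathbb D_m&0\end{pmatrix}\qquad(q=m\delta).
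\]
In each disc $U$, the operator $\cD_m$ has a self-adjoint local inverse $\cG$, with kernel $\cG(b,w)=2G(b,w)/(\delta\varrho_w)$.

\begin{lemma}\label{lem:edge}
For a cutoff $\chi$ and $1\le k\le6$, the operators $[\cD_m,\chi]$ and $\partial_m^k\cD_m$ are edge operators of sizes $C_\ell$ and $C_\ell\delta^{k-1}$. As $q\to0$,
\begin{equation}\label{eq:nuq}
\varrho_w\nu_q(e)=\nu(e)-4q\sin\theta_e\cos(\phi_x+\theta_e/2)+O(q^2\sin\theta_e).
\end{equation}
\end{lemma}
\begin{proof}
The first claim holds because $e$ has length $2\delta\cos(\theta_e/2)$. The others follow once $|\partial_q^k(\varrho_w\nu_q(e))|\le C_\ell\sin\theta_e$ is known. For $\theta_e\le\pi/2$, this is due to the factor $\sin(\theta_e/2)$ in $E(\theta_e)$. If $\theta_e=\pi-\varepsilon$, the largest angle at $w$ is at least $\pi-\varepsilon$. So $(\phi_x,\theta_e)$ is within $2\varepsilon$ of $(\phi^*_w,\pi)$ or of $(\phi^*_w+\pi,\pi)$. At these two points, $\varrho_w\nu_q=2$ for all $q$.
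\end{proof}

Our operators on $\ws$ form families $X_t$ on which deck transformations act by shifts of $t$. Let $\tau(X)$ be the mean over $t$ of the sum of the diagonal entries over a fundamental domain. This is a finite trace. For invertible $X$, the Fuglede--Kadison determinant $\exp\tau\log|X|$ is multiplicative, and $d\,\tau\log|X|=\Re\tau(X^{-1}dX)$ \cite{FK}. Set
\[
\Phi(m,\mu)=\frac12\tau\log|\cD_m+i\mu|-\frac12\sum_{v\in B\sqcup W}\log\frac\delta{2A_v}.
\]
Then $\Phi(m,0)=\tau\log|\varrho D_q|$, computed with unweighted norms. Define $\Phi_\Si(\mu)$ in the same way, from $D_L$ on $\Si$ and the ordinary trace. Thus $\Phi_\Si(0)=\log|\det D_L|$.

\subsection{Computing the determinant}

We have $\log\vartheta(\phi)=l_0+\sum_{n\ge1}l_n\cos n\phi$, where $l_n=(-1)^{n-1}/(n\sinh r_n)$ and $r_n=n\ell/2$. Define
\[
\cF_q(\theta)=\frac\theta{2\pi}\log\frac{2E(\theta)}{E(\pi)}+\frac1{2\pi}\sum_{n\ge1}\frac{\sin n\theta}{n^2}\Big(\frac{r_n}{\sinh^2r_n}+\coth r_n\Big).
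\]

\begin{theorem}\label{thm:mass}
There is $m_0$, depending only on $\Si$, such that for $m_0\le m<1/\delta$ we have $\|\cD_m^{-1}\|\le C_\ell$ and
\[
\Phi(m,0)=\sum_e\cF_q(\theta_e)-\varkappa\ell+O(e^{-cm}).
\]
\end{theorem}
\begin{proof}
We first compare the derivatives in $\ell$. Choose a finite partition of unity $\{\chi_j\}$ on $\Si$ by cutoffs supported in discs $U_j$ as in Section~\ref{sec:inv}, with one disc for each singularity. Let $\tilde\chi_j$ be a cutoff in $U_j$ equal to $1$ near the support of $\chi_j$. Summing over all lifts to $\ws$, put
\[
\cP=\sum\tilde\chi_j\cG_j\chi_j,\qquad\cQ=\sum[\cD_m,\tilde\chi_j]\cG_j\chi_j,\qquad\text{so that }\cD_m\cP=1+\cQ .
\]
Let $r$ be the distance to the singularities, truncated at $1$. By \eqref{eq:Gbound}, $\|\cP\|\le C_\ell$, and the kernels of $\cQ$ and $\cP\cQ$ have bounded range and are at most $Ce^{-cm_*}(r(v)r(v'))^{-1/2}$. So $\|\cQ\|\le1/2$ for $m\ge m_0$. The self-adjoint operator $\cD_m$ is then invertible, and $\cD_m^{-1}=\cP-\cP\cQ+\cD_m^{-1}\cQ^2$.

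Insert this in $\dot\Phi=\Re\tau(\dot{\mathbb D}_m\mathbb D_m^{-1})$, where $\dot{\mathbb D}_m$ is an edge operator of size $C_\ell m$. The second term contributes $O(e^{-cm_*})$ by the kernel bound. So does the third, since $\tau(\cQ^*\cQ)=O(e^{-cm_*})$. By Propositions~\ref{prop:G} and~\ref{prop:cone}, the first term gives
\[
\dot\Phi=\sum_w\langle\partial_\ell\log\varrho_w\rangle+\sum_e\langle P_e\,\partial_\ell\log\nu_q(e)\rangle-\varkappa+O(e^{-cm_*}).
\]
Here $\langle\log\varrho_w\rangle=\log(2/E(\pi))+2l_0$ and $|W|=\sum_e\theta_e/2\pi$. By \eqref{eq:P} and Parseval's identity,
\[
\langle P_e\,\partial_\ell\log\nu_q(e)\rangle=\frac{\theta_e}{2\pi}\partial_\ell(\log E(\theta_e)-2l_0)+\frac\ell{2\pi}\sum_nn\,l_n\dot l_n\sin n\theta_e .
\]
So the first two sums in $\dot\Phi$ add up to $\sum_e\dot\cF_q(\theta_e)$. The error integrates to $O(e^{-cm})$ over $(0,\ell)$, since $d\ell=-2\,dm/m$.

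It remains to show that $\Phi(m,0)-\sum_e\cF_q(\theta_e)\to0$ as $\ell\to0$, for fixed $\G$. Constants may now depend on $\G$. Let $a_x\in[-\pi,\pi)$ represent $\phi_x$. Jacobi's imaginary transformation gives $\vartheta(\phi_x)\asymp\ell^{-1/2}e^{-a_x^2/2\ell}$ and $E(\theta)\asymp\ell e^{\theta(2\pi-\theta)/2\ell}$. Therefore
\[
\nu_q(e)\asymp\ell^2e^{(\pi^2-c_e)/\ell},\qquad c_e=(\pi+\min(a_x,a_y))(\pi-\max(a_x,a_y)).
\]
The edges with $a_y<a_x$ form a perfect matching $M_t$. Let $a_1<\dots<a_k$ be the values around a vertex. Then $k\ge3$, and their cyclic gaps are at least $\theta_{\min}=\min_e\theta_e$. The edge of $M_t$ has $c_e=(\pi+a_1)(\pi-a_k)$, and the others have $c_e=(\pi+a_j)(\pi-a_{j+1})$. The latter exceeds the former by at least $\theta_{\min}\min(\pi+a_j,\pi-a_{j+1})$.

Fix $0<\varepsilon<\theta_{\min}/2$, and call a face exceptional if $|a_x|>\pi-\varepsilon$. The boundaries of the exceptional faces are disjoint $M_t$-alternating cycles. Let $D_M$ be the part of $D_q$ supported on $M_t$. By the above, $D_M^{-1}D_q=Y+o(1)$ in norm, where $Y$ is the identity except for one block with bounded entries at each exceptional face. Each block has determinant at least $1$, by Proposition~\ref{prop:flat}. So $Y^{\pm1}$ are bounded uniformly in $t,\ell,\varepsilon$, and $\tau\log|Y|=O(\varepsilon)$. As $\varepsilon$ is arbitrary,
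\begin{align*}
\tau\log|D_q|&=\sum_e\langle\mathbf 1_{e\in M_t}\log\nu_q(e)\rangle+o(1)\\
&=\sum_e\Big(\frac{\theta_e}{2\pi}(\log E(\theta_e)-2l_0)+\frac1\pi\sum_n\frac{\sin n\theta_e}{n^2\sinh r_n}\Big)+o(1).
\end{align*}
The function $r/\sinh^2r+\coth r-2/\sinh r$ is bounded and tends to $0$ as $r\to0$. Adding $\sum_w\langle\log\varrho_w\rangle$ completes the proof.
\end{proof}

\section{The scaling limit}\label{sec:limit}

By compactness and \eqref{eq:theta}, it suffices to prove the main theorem along sequences $(\G,L)$ with $\delta\to0$ for which $L$ and $\xi$ converge. We fix such a sequence and omit its index. The bundles are identified with their limits so that the connections differ by forms that vanish near $S$ and tend to zero smoothly. We treat together the operator $\cD_m$ on $\ws$, for fixed $m\ge0$ and $t$, and the operator $\cD_0$ on $\Si$. Constants may depend on an upper bound for $m$.

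\subsection{Convergence of resolvents}

Let $\cD_m^c$ be the self-adjoint operator built, as $\cD_m$ is from $\mathbb D_m$, from
\[
\mathbb D^c_m=\begin{pmatrix}\partial_{\bar z}&-m\\-m&\partial_z\end{pmatrix}\quad\text{acting on }(L_0\otimes\eta)\oplus(\bar L_0\otimes\eta\xi),
\]
with the domains of Paragraph~\ref{sub:cont}. Its diagonal entries are $\bar\partial_L$ and $-\bar\partial^*_{L\otimes\xi}$. On $\ws$, the bundles $\eta$ and $\xi$ are trivial, and $(\cD_m^c)^2=(\cD_0^c)^2+m^2$.

The operator $\cD^c_m$ acts on sections $F$ consisting of one pair $(F_1,F_2)$ for each color. Define $(IF)(v)=F_1(v)+e^{-i\phi_v}F_2(v)$, where we use the pair of the color of $v$, and $F_j(v)$ is the mean over the star. Then $\|I\|\le\sqrt2$. For a {\bf test section}, that is, a smooth one with compact support off the singularities, define $I'F$ in the same way using point values.

\begin{lemma}\label{lem:cons}
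We have $\langle IF,IF'\rangle\to\langle F,F'\rangle$ for all $F,F'\in L^2$. For test sections, $\cD_mI'F-I\cD^c_mF\to0$ and $(\partial_m\cD_m)IF-I(\partial_m\cD_m^c)F\to0$ in norm.
\end{lemma}
\begin{proof}
Around any vertex, the sums $\sum\nu(e)e^{i\gamma}$ and $\sum\sin\theta_e\,e^{2i\gamma}$ telescope to zero, as in \cite[Proposition~2.2]{Cim}. For a test function $\chi$, \eqref{eq:phi} gives
\[
\sum_wA_we^{i\phi_w}\chi(w)=\delta^2\sum_e\sin\theta_e\,e^{i\phi_b-2i\gamma}\chi(b)+O(\delta)=O(\delta),
\]
and likewise for black vertices. The first claim follows by density. The same two sums, Taylor's formula and \eqref{eq:nuq} give $\mathbb D_mF_1=\partial_{\bar z}F_1-me^{-i\phi_w}F_1+O(\delta)$. The formula for $F_2$ follows, since $D_q(e)e^{-i\phi_b}=e^{-i\phi_w}\overline{D_q(e)}$. The adjoint and the derivative in $m$ are treated identically.
\end{proof}

We say that a bounded sequence of operators $X$ converges {\bf strongly} to $X^c$ if $XIF-IX^cF\to0$ for all $F$, and likewise for the adjoints. It converges {\bf in the Schatten class $\fS_p$} if $X^c\in\fS_p$ and $\|X-IX^cI^*\|_p\to0$. Lemma~\ref{lem:cons} and finite rank approximation give the usual rules. Strongly convergent factors preserve convergence in $\fS_p$, products converge according to H\"older's inequality, and convergence in $\fS_1$ implies convergence of traces. By Lemmas~\ref{lem:edge} and~\ref{lem:cons}, the operators $\chi$, $[\cD_m,\chi]$ and $\partial_m\cD_m$ converge strongly.

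\begin{proposition}\label{prop:res}
For $\mu>0$, the resolvent $\cR=(\cD_m+i\mu)^{-1}$ converges strongly to $\cR^c=(\cD^c_m+i\mu)^{-1}$, and $\chi\cR$ converges in $\fS_4$ for every cutoff $\chi$. In particular, on $\Si$ the eigenvalues of $\cD_0$ converge, with multiplicities, to those of $\cD_0^c$.
\end{proposition}
\begin{proof}
Let $\chi,\tilde\chi$ be cutoffs in a disc $U$, with $\tilde\chi=1$ near the support of $\chi$. Then
\begin{equation}\label{eq:fact}
\chi\cR=\chi\cG\,\big(\tilde\chi-([\tilde\chi,\cD_m]+i\mu\tilde\chi)\cR\big),
\end{equation}
and the last factor is bounded. By \eqref{eq:Gbound}, the kernel of $\cG$ is dominated on $U\times U$ by $C(d^{-1}+r^{-1/2}\otimes r^{-1/2})$. This kernel is in $\fS_4$, because its iterate is square integrable. It also maps $L^2$ to $L^p$ for all $p<4$.

Let $f=\cR IF$, and let $V$ be a weak limit point of $I^*f$. By \eqref{eq:fact}, $V\in L^p_{loc}$ for all $p<4$. By Lemma~\ref{lem:cons}, $(\cD_m^c+i\mu)V=F$ off the singularities. So $V$ lies in the domain, and $V=\cR^cF$. Also $\mu\|f\|^2=|\Im\langle IF,f\rangle|\to\mu\|V\|^2$, whence $f-IV\to0$. The same argument applies to $-\mu$, which proves strong convergence.

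Now let $U$ be flat. In the half $s<0$ of \eqref{eq:G0}, substitute $e^{-iu}=\delta\lambda$. Lemma~\ref{lem:exp} gives the limit of the integrand, and Lemma~\ref{lem:decay} dominates it. The other half is given by \eqref{eq:conj}. Locally uniformly off the diagonal, we find $\cG(b,w)=J+e^{i(\phi_w-\phi_b)}\bar J+o(1)$, where
\begin{equation}\label{eq:J}
J=-\frac1\pi\int\Big(1+\frac m\lambda e^{-i\phi_b}\Big)\Big(1+\frac m\lambda e^{i\phi_w}\Big)e^{\lambda(b-w)+m^2\overline{(b-w)}/\lambda}\,d\lambda .
\end{equation}
The integral runs outwards along $\{\lambda(b-w)<0,\ |\lambda|\ge m\}$. So $\cG(b,w)$ is asymptotic to a combination of the four phases $e^{-ij\phi_b}e^{ik\phi_w}$, $j,k\in\{0,1\}$, whose coefficients are fixed continuous functions of $b-w$. This is the form of the kernel of an operator $IX^cI^*$. By dominated convergence, $\cG$ restricted to $U$ converges in $\fS_4$, and by \eqref{eq:fact} so does $\chi\cR$.

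Finally, if $0\le\chi\le1$ is supported close to a singularity, then \eqref{eq:fact} with a fixed $\tilde\chi$ shows that $\|\chi\cR\|_4$ is uniformly small. A partition of unity concludes the proof.
\end{proof}

\subsection{Convergence of determinants}

We show that the discrete and continuous log-determinants differ asymptotically by a polynomial, and identify this polynomial at large mass. This way of fixing a constant is borrowed from \cite{BFK}.

Let $k(T)=\frac14\tau\big(e^{-T(\cD_0^c)^2}\big)$ on $\ws$. For $\lambda=m^2+\mu^2>0$, set
\[
\Phi^c(m,\mu)=\frac A\pi\lambda(1-\log\lambda)+\varkappa'\log\lambda-\int_0^\infty\Big(k(T)-\frac A{\pi T}-\varkappa'\Big)e^{-\lambda T}\frac{dT}T .
\]
By \eqref{eq:heat}, the integral is $O(1/\lambda)$ as $\lambda\to\infty$. Define $\Phi^c_\Si(\mu)$ by the same formula on $\Si$, with $m=0$. This is the usual zeta regularization, so
\[
\Phi^c_\Si(\mu)=\tfrac12\log\det(\Delta_L+\mu^2)+\tfrac12\log\det(\Delta_{L\otimes\xi}+\mu^2).
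\]

\begin{lemma}\label{lem:poly}
Let $\Pi$ and $\Pi_\Si$ be the Taylor polynomials of degree $5$ of $\Phi-\Phi^c$ at $(0,1)$ and of $\Phi_\Si-\Phi_\Si^c$ at $1$. Then $\Phi-\Phi^c-\Pi\to0$ at every $(m,\mu)\in[0,\infty)^2$ with $\mu>0$ or $m>m_0$. Moreover, $e^{\Phi_\Si-\Pi_\Si}\to e^{\Phi^c_\Si}$ at every $\mu\ge0$.
\end{lemma}
\begin{proof}
A sixth derivative of $\Phi$ is a fixed combination of terms $\Re\tau(\cR\mathcal B_1\cdots\cR\mathcal B_j)$, where the $\mathcal B_i$ are derivatives of $\cD_m+i\mu$ of total order $6$. By Lemma~\ref{lem:edge}, $\prod\|\mathcal B_i\|=O(\delta^{6-j})$. For $\Phi^c$ the same formula holds, with only the terms $j=6$.

Write $\tau(X)=\langle\tr\chi X\rangle$ for a cutoff $\chi$ whose translates sum to $1$. If $\chi'=1$ on the support of $\chi$, then
\[
\chi\cR=\chi\cR\chi'+\chi\cR[\cD_m,\chi']\cR .
\]
Repeated use of this identity puts a cutoff in front of each of the first $\min(j,4)$ resolvents. By Proposition~\ref{prop:res}, the terms with $j=6$ converge to their continuous counterparts, and those with $j=4,5$ are $O(\delta)$. The kernel of $\cG$ is $O(\delta^{-1})$. So \eqref{eq:fact} gives $\|\chi\cR\|_2=O(\delta^{-1})$, and the terms with $j=2,3$ are $O(\delta)$. Using \eqref{eq:fact} on both sides shows that the kernel of $\cR$ is $O(\delta^{-2})$ near the diagonal, so the term $j=1$ is $O(\delta^3)$.

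These bounds are uniform in $t$, and need only bounds on $m$ and $\|\cR\|$. By Theorem~\ref{thm:mass}, they hold uniformly on the segment from $(0,1)$ to $(m,\mu)$. Taylor's formula and dominated convergence give the first claim, and also the second one for $\mu>0$.

For $\mu=0$, first remove from $\Phi_\Si$ and $\Phi_\Si^c$ the terms $\frac14\log(\lambda_i^2+\mu^2)$ of the finitely many eigenvalues $\lambda_i$ that tend to, or equal, zero. This changes $\Pi_\Si$ by $o(1)$, and the remaining sixth derivatives are bounded down to $\mu=0$. Apply Taylor's formula, exponentiate, and restore the removed factors.
\end{proof}

\begin{lemma}\label{lem:loc}
Uniformly in $\G$ and $L$, we have $\Phi_\Si(\mu)-\Phi(0,\mu)=O(1/\mu)$ for $\mu\ge1$.
\end{lemma}
\begin{proof}
Let $\cR_\Si$ and $\cR$ be the resolvents on $\Si$ and $\ws$. Identify a disc $U$ with one of its lifts. Take cutoffs $\chi,\chi_1,\dots,\chi_5$ in $U$, each equal to $1$ near the support of the previous one. Then
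\[
\cR_\Si\chi-\chi_5\cR\chi=\pm\cR_\Si[\cD_0,\chi_5]\cR[\cD_0,\chi_4]\cR\cdots[\cD_0,\chi_1]\cR\chi .
\]
By \eqref{eq:fact}, the factors $[\cD_0,\chi_i]\cR$ are bounded in $\fS_4$, uniformly in $\mu\ge1$. Use this for four of them, and bound the other two resolvents by $1/\mu$. The trace is then $O(\mu^{-2})$. Summing over a partition of unity shows that the derivative of $\Phi_\Si(\mu)-\Phi(0,\mu)$ is $O(\mu^{-2})$. For fixed $\G$, this difference vanishes as $\mu\to\infty$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:A}]
Expanding the definition of $\cF_q$ gives
\[
\cF_q(\theta)=\cF(\theta)+q^2\Big(a(\theta)+\frac\ell\pi\sin\theta\Big)+O(q^4\ell\sin\theta)
\]
for some function $a$, uniformly in $\theta$. Recall that $\delta^2\sum_e\sin\theta_e=A$ and $\ell=-\log(m^2\delta^2)$. By Theorem~\ref{thm:mass} and Lemma~\ref{lem:poly}, there is a number $a_\G$ such that for each fixed $m>m_0$,
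\[
\Pi(m,0)-a_\G m^2-\log\mathcal Z(\G)=(\varkappa-\varkappa')\log m^2+O(m^{-2})+o(1),
\]
where the constant in $O(m^{-2})$ does not depend on $m$. The left side is a sequence of polynomials of degree at most $5$, bounded at each $m>m_0$. Its coefficients are therefore bounded. Any limit point is a polynomial equal to $(\varkappa-\varkappa')\log m^2+O(m^{-2})$. So $\varkappa'=\varkappa$, and the limit point is zero. Evaluating at $m=0$, we get $\Pi(0,0)=\log\mathcal Z(\G)+o(1)$.

Similarly, Lemmas~\ref{lem:poly} and~\ref{lem:loc} give $\Pi_\Si(\mu)-\Pi(0,\mu)=O(1/\mu)+o(1)$ for each $\mu\ge1$, so this polynomial tends to zero too. Hence $\Pi_\Si(0)=\log\mathcal Z(\G)+o(1)$. The last claim of Lemma~\ref{lem:poly}, at $\mu=0$, is now \eqref{eq:A}.
\end{proof}

\subsection{The dimer partition function}

To separate the homology classes we also need the phase of the determinant. We obtain it by varying the twist, as in \cite{Dub,Bas}.

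\begin{proof}[Proof of \eqref{eq:B}]
In this proof $y$ denotes a cohomology class, represented by a form as in Paragraph~\ref{sub:cont}. Realize $D_{L_y}$ by multiplying the entries of $D_{L_0}$ by $\exp(2\pi i\int_ey)$, and put
\[
\Psi_\G(y)=\exp\Big(-i\sum_e\theta_e\int_ey\Big)\det D_{L_y}.
\]
By Proposition~\ref{prop:flat}, the Pfaffian formula for flat phases \cite[Corollary~4.4]{Cim} applies. It provides $2^{2g}$ points $y_j$ in a fixed bounded set, and constants $c_j$ of modulus $2^{-g}$, such that every matching contributes exactly its weight to $\sum_jc_j\Psi_\G(y_j)$. The Gauss sums $\sum_jc_je^{2\pi i\,y_j(h)}$ have modulus one for all $h\in\mathcal H_\G$. In particular, $\Psi_\G$ is a Fourier series in the $e^{2\pi i\,y(h)}$, with coefficients of modulus $Z_h$.

Write the limit of $\xi$ as $e^{2\pi iy_\xi}$, and suppose that $\bt(y)\bt(y+y_\xi)\ne0$. Then $\cD_0^c$ is invertible, so Proposition~\ref{prop:res} extends to $\mu=0$. By \eqref{eq:fact} and its adjoint, in a flat disc
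\[
\chi(\cR-\cG)\chi=-\chi\cG[\tilde\chi,\cD_0]\big(\tilde\chi-\cR[\cD_0,\tilde\chi]\big)\cG\chi .
\]
On the right, $\cG$ is evaluated only at separated points, where \eqref{eq:J} applies with $J=1/(\pi(b-w))$. The same identity holds in the continuum. Hence, uniformly over the edges in a compact set off $S$,
\[
(\cR-\cG)(b,w)=U_y(w,w)-e^{-2i\gamma}\,\overline{U_{y+y_\xi}(w,w)}+o(1).
\]
Since $P_e=\theta_e/2\pi$ at $q=0$, the derivative of $\log\Psi_\G$ in a direction $a$ equals
\[
2\pi i\sum_e\delta^2\sin\theta_e\,\big(a_ze^{2i\gamma}+a_{\bar z}+O(\delta)\big)(\cR-\cG)(b,w).
\]
The terms in $e^{\pm2i\gamma}$ cancel around each white vertex. So $d\log\Psi_\G\to\varpi_y+\overline{\varpi_{y+y_\xi}}$, in the notation of \eqref{eq:Quillen}. The convergence is locally uniform, since $L$ was allowed to vary along the sequence. By \eqref{eq:theta}, the limit is $d\log\Psi$, where
\[
\Psi(y)=\bt(y)\,\overline{\bt(y+y_\xi)}\,e^{-\pi\bar y\cdot(y+y_\xi)-\pi|y_\xi|^2/2}.
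\]
Moreover, $|\Psi|$ is the main term of \eqref{eq:A}, and the complement of its zero set is connected. Therefore $\Psi_\G/\mathcal Z(\G)$, multiplied by a constant of modulus one, converges to $\Psi$ locally uniformly on all of $H^1(\Si;\R)$.

The theta functions with the automorphy of $\bt$ form a line, and its reproducing kernel is the periodized Bargmann kernel. This classical identity reads
\[
\bt(y)\overline{\bt(y')}=N\sum_{n\in H^1(\Si;\Z)}\bar\epsilon_n\,e^{-\pi y\cdot\bar n-\pi|n|^2/2+\pi(y+n)\cdot\bar y'}.
\]
Substituting $y'=y+y_\xi$ exhibits $\Psi$ as a Fourier series in the $e^{2\pi i\Im(\bar y\cdot(n-y_\xi))}$, with coefficients of modulus $Ne^{-\pi|n-y_\xi|^2/2}$. In other words, the coefficient of frequency $h$ has modulus $Ne^{-\pi\|h\|^2/2}$. Comparing quasi-periods and Fourier coefficients gives the first formula in \eqref{eq:B}.

For the second formula, Fatou's lemma gives the lower bound. For the upper bound, pass to a subsequence along which the $y_j$ and $c_j$ converge. Then $Z(\G,\nu)/\mathcal Z(\G)\to|\sum_jc_j\Psi(y_j)|$. This is at most $N\sum_he^{-\pi\|h\|^2/2}$, because the Gauss sums have modulus one.
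\end{proof}

\subsection{Examples}

Any graph as in the theorem has refinements of arbitrarily small radius: cut each rhombus into $k\times k$ equal rhombi, with $k$ odd. We end with three special cases.

\smallskip\noindent{\bf The sphere.} Here $\cJ$ is a point, and $Z(\G,\nu)\sim\mathcal Z(\G)\det\Delta_{L_0}$. For the double of a rectangle, which has four cone angles $\pi$, the power of the radius is $\delta^{-1/2}$.

\smallskip\noindent{\bf The torus.} Without singularities, $\varkappa=0$, and $\det\Delta_L$ is the squared modulus of a theta constant divided by Dedekind's function. So \eqref{eq:A} extends Ferdinand's formula to isoradial graphs with no periodicity.

\smallskip\noindent{\bf Genus two.} The square lattice example of \cite[Section~4.4]{Cim} has one singularity, of angle $6\pi$, so $2\varkappa=2/9$. Consider any sequence of graphs on this surface with $\delta\to0$ and $\xi=1$. The $16$ Kasteleyn determinants, divided by $\delta^{2/9}\exp\sum_e\cF(\theta_e)$, converge in modulus to the numbers $\det\Delta_L$. Six of these vanish. The other ten are proportional to the squared moduli of the even theta constants, in line with the observations of \cite{CSM}.

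\end{document}
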